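\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{indentfirst}
\usepackage[hidelinks]{hyperref}

\newcommand{\from}{\colon}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\models}{\vDash}
\newcommand{\inverse}{^{-1}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\NIP}{\mathsf{NIP}}
\newcommand{\RCF}{\mathsf{RCF}}
\newcommand{\rH}{\widetilde H}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\st}{st}
\DeclarePairedDelimiter{\set}{\{}{\}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\seq}{\langle}{\rangle}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
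\newtheorem{thm}[defin]{Theorem}
\newtheorem{pr}[defin]{Proposition}
\newtheorem{co}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{rem}[defin]{Remark}
\newtheorem{fact}[defin]{Fact}
\newtheorem{ass}[defin]{Assumption}
\newtheorem{question}[defin]{Question}
\newtheorem{claim}{Claim}[defin]
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]}{\end{proof}}

\title{The Amalgamation Property for automorphisms\\ of ordered fields and of their o-minimal expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
Any two extensions of an ordered field with an automorphism can be amalgamated. We prove this for the models of an arbitrary o-minimal theory expanding that of real closed fields, and conclude that the corresponding existentially closed structures have a dependent positive theory, also in the presence of a convex valuation.

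The proof is topological. Along the way, we bound the Betti numbers of an open definable set near a complete type, and obtain a Brouwer Fixed Point Theorem twisted by the automorphism. The latter yields the Intermediate Value Property for all difference polynomials on existentially closed structures.
\end{abstract}

\tableofcontents

\bigskip

Whoever has applied the ratio test to a series has come close to computing in an ordered field with an automorphism: rational functions of $t$ are ordered by their behaviour at infinity, and substituting $t+1$ for $t$ respects this order. Such structures, which we call \emph{ordered difference fields}, are the natural home of the asymptotic study of difference equations. Further examples are given by Hardy fields invariant under translation, by transseries with composition by a fixed positive infinite element, and by Hahn fields over an ordered abelian group (an \emph{oag}) with an automorphism.

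Suppose that two systems of difference equations and inequalities over an ordered difference field $A$ can each be solved in some extension of $A$. Can they be solved in the same extension? This amounts to asking for the \emph{Amalgamation Property}, or AP: given embeddings $A\to B$ and $A\to C$, there should be a structure $D$ and embeddings $B\to D$ and $C\to D$ which agree on $A$. All maps are required to commute with the automorphisms.

The usual way to amalgamate automorphisms is to amalgamate the underlying structures canonically. This works over models of a stable theory~\cite{Las}, and more generally when there is a stationary independence relation~\cite[Lemma~5.1]{BK}. Orders get in the way. For instance, the map $x\mapsto \sigma(x)+x$ is strictly increasing, so if both $B$ and $C$ contain a new solution of $\sigma(x)+x=a$, then every amalgam has to identify the two. The shape of the amalgam thus depends on the automorphism, and for two automorphisms the AP is false (Remark~\ref{rem:two}).

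Dobrowolski and Mennuni~\cite{DM} overcame this problem in the linear case, proving the AP for oags with an automorphism. Their proof rests on the factorisation of linear difference operators into factors of degree at most two. Together with Gallinaro~\cite{DGM}, they went on to show that, for valued difference fields of residue characteristic zero with an angular component, an amalgamation problem is solvable as soon as the residual one is. As far as we know, the case of ordered fields has remained open. We settle it in a form that also applies, for example, to the theory of the real exponential field.

\begin{alphthm}[Theorem~\ref{thm:ap} and Corollary~\ref{co:fields}]\label{athm:ap}
Let $T$ be a complete o-minimal theory expanding the theory of real closed fields. The category of models of $T$ with an automorphism, with the elementary embeddings commuting with the automorphisms, has the Amalgamation Property. So does the category of ordered difference fields.
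\end{alphthm}

The theorem of Dobrowolski and Mennuni is recovered by looking at multiplicative groups (Remark~\ref{rem:oags}). One may also add a convex valuation, with no need for angular components and no condition on the base (Corollary~\ref{co:valued}).

We regard Theorem~\ref{athm:ap} as a fixed point theorem. The ways of amalgamating $B$ and $C$ as models of $T$ form a space of types on which $\sigma$ acts, and we are looking for a fixed point of this action. A type is an intersection of cells, so this space should be acyclic, and one would like to invoke Lefschetz. However, even contractible continua may have self-maps without fixed points~\cite{Kin}. What is missing is local connectedness, in the homological sense of~\cite{Beg}.

This is where most of the work lies. The usual bounds on Betti numbers apply to a single definable family, and to the intersection of such a family when it is decreasing~\cite[Section~10]{BF}. A type need not be of this kind: to describe a transcendental formal curve in the real plane one needs algebraic curves of unbounded degree. In Section~\ref{sec:finiteness} we prove that a bound exists nonetheless.

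\begin{alphthm}[Theorem~\ref{thm:betti}]\label{athm:betti}
Let $A\preceq B,C$ be models of $T$, with $A$ cofinal in $B$. Let $b\in B^n$, and let $U\subseteq C^n$ be open and $C$-definable. There is $N\in\omega$ such that every $A$-definable set containing $b$ has an $A$-definable subset $K$, still containing $b$, for which the Betti numbers of $U\cap K(C)$ add up to at most $N$.
\end{alphthm}

The proof combines two classical ideas, the estimation of Betti numbers by counting critical points~\cite{Mil} and Khovanskii's method of counting regular solutions by following curves~\cite{Kho}. We use the latter to get rid of the parameters of $U$ one at a time. When none is left, the remaining solutions are defined over the base, and a small enough neighbourhood of the type misses them.

In Section~\ref{sec:fixed} we prove the fixed point theorem that we need, by a trace argument modelled on those of Eilenberg--Montgomery~\cite{EM} and Begle~\cite{Beg}. Although $\sigma$ is not definable, it acts on definable singular chains, and this is enough. Fixed points of definable maps in spaces of types, with no automorphism involved, were obtained by Brumfiel~\cite{Bru} and Edmundo~\cite{Edm}. A first application, given in Section~\ref{sec:ivp}, is a non-linear counterpart of~\cite[Theorem~C]{DM}, which concerns minima of affine difference polynomials.

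\begin{alphthm}[Theorems~\ref{thm:brouwer} and~\ref{thm:ivp}]\label{athm:ivp}
Let $(M,\sigma)$ be existentially closed among the models of $T$ with an automorphism.
\begin{enumerate}
\item If $X\subseteq M^n$ is definable, closed, bounded and acyclic, and $\Phi\from X\to\sigma(X)$ is definable and continuous, then $\sigma(x)=\Phi(x)$ for some $x\in X$.
\item If $F\from M^{n+1}\to M$ is definable and continuous, then the function $x\mapsto F(x,\sigma(x),\ldots,\sigma^n(x))$ has the Intermediate Value Property.
\end{enumerate}
\end{alphthm}

We prove Theorem~\ref{athm:ap} in Section~\ref{sec:ap}, and draw its model-theoretic consequences in Section~\ref{sec:nip}. By~\cite{KS}, ordered difference fields have no model companion, so there is no Tarski theorem for them in the literal sense. Amalgamation provides a substitute: in existentially closed structures, the quantifier-free type of a tuple determines its existential type. It follows that these structures are dependent, in the sense introduced for positive logic in~\cite{DM}.

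\begin{alphthm}[Theorem~\ref{thm:nip}]\label{athm:nip}
The positive theory of models of $T$ with an automorphism is $\NIP$, and so is that of ordered difference fields. This remains true after adding a $T$-convex valuation ring invariant under the automorphism.
\end{alphthm}

The order is essential here. Existentially closed difference fields have a pseudofinite fixed field, hence the Independence Property.

\section{Preliminaries}\label{sec:prelim}
\subsection{O-minimal fields and their automorphisms}

\begin{ass}
Throughout, $T$ is a complete o-minimal theory expanding the theory $\RCF$ of real closed ordered fields. Its language $L$ has a function symbol for each $\emptyset$-definable function.
\end{ass}

The second condition is arranged by an expansion by definitions. By definable choice, it makes $T$ universal and gives it quantifier elimination, so substructures are models and embeddings are elementary. We write $A\seq b$ for the model of $T$ generated by $A$ and $b$. The words \emph{definable} and \emph{type} refer to $L$ and allow parameters, unless we say otherwise. An $A$-definable set $X$ may be evaluated in any $M\supseteq A$, and we write $X(M)$ when this needs stressing. A definable set is \emph{compact} iff it is closed and bounded. Continuous definable images of compact sets are compact.

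\begin{defin}
Let $T_\sigma$ be the theory, in the language $L\cup\set{\sigma,\sigma\inverse}$, of models of $T$ with an automorphism and its inverse. A model $M$ of a universal theory is \emph{existentially closed} iff every quantifier-free formula over $M$ with a solution in a larger model has one in $M$.
\end{defin}

We let $\sigma$ act on tuples coordinatewise. If $X\subseteq M^n$ is definable then so is $\sigma X$, by the same formula with $\sigma$ applied to the parameters.

\begin{rem}\label{rem:rc}
An embedding of ordered domains extends uniquely to the real closures of their fraction fields. Hence every ordered domain with an automorphism extends functorially to a model of $\RCF_\sigma$. It follows that the existentially closed ordered difference fields are the reducts of the existentially closed models of $\RCF_\sigma$.
\end{rem}

We freely use the basics of o-minimality, as found in~\cite{vdD,Cos}: $\cC^r$ cell decomposition, triangulation, Hardt triviality, and definable calculus, including the Implicit Function Theorem and Sard's Theorem. A tuple $b$ is \emph{generic} over $A$ iff none of its coordinates is definable over $A$ and the other ones. In this case, every $A$-definable set containing $b$ contains it in its interior, and every $A$-definable function is $\cC^r$ near $b$, for each $r\in\omega$.

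\begin{fact}\label{fact:omin}
Let $A\subseteq M$ be models of $T$.
\begin{enumerate}
\item\label{point:fibre} If $X\subseteq M^k\times M^m$ is $A$-definable, $e\in M^m$ is generic over $A$, and the fibre $X_e$ is open, then $X_e$ is also the fibre at $e$ of the interior of $X$ \cite[Chapter~6, Section~2]{vdD}.
\item\label{point:zero} For every $r\in\omega$, every closed definable subset of $M^n$ is the zero set of a definable $\cC^r$ function $M^n\to M$ (\cite[Theorem~C.11]{vdDM}; see also~\cite{FK} for arbitrary real closed fields).
\item\label{point:tri} If $\mu$ is a continuous definable function on a compact set $X\subseteq M^n$, then $X$ has a definable triangulation in which $\mu$ is affine on every simplex \cite[Theorem~4.5]{Cos}.
\end{enumerate}
\end{fact}

A \emph{gap} of $M$ is a cut whose left side is non-empty with no maximum, and whose right side is non-empty with no minimum. An interval \emph{around} a gap is an open interval with one endpoint on each side.

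\begin{lemma}\label{lemma:cofinal}
Let $A\subseteq B$ be models of $T$, with $A$ cofinal in $B$.
\begin{enumerate}
\item Every $t\in B\setminus A$ realises a gap of $A$.
\item If $b\in B^n$, then every $A$-definable $Y\ni b$ has a compact $A$-definable subset containing $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first point holds because $\abs t$ and each $1/\abs{t-a}$, for $a\in A$, are bounded by elements of $A$. For the second, we may assume that $Y$ is a cell, so that $\overline Y\setminus Y$ is closed. Take the set of those $x\in\overline Y$ with $\abs x\le a$ which have distance at least $1/a$ from all points of $\overline Y\setminus Y$, for a large enough $a\in A$.
\end{proof}

\subsection{A little homology}

Fix $M\models T$. For a definable set $X$, let $S_*(X)$ be the chain complex, with rational coefficients, generated by the continuous definable maps from standard simplices to $X$. The \emph{support} of a chain is the union of the images of the maps occurring in it. We write $H_*(X)$ for its homology and $\rH_*(X)$ for its reduced homology in non-negative degrees; in particular $\rH_*(\emptyset)=0$. We call $X$ \emph{acyclic} iff $X\ne\emptyset$ and $\rH_*(X)=0$. If $\Lambda$ is a finite simplicial complex, then ordering its vertices makes its simplicial chain complex $\Ch_*(\Lambda)$ a subcomplex of $S_*(\abs\Lambda)$.

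\begin{fact}[\cite{Woe,EW}]\label{fact:homology}
The functor $H_*$ satisfies the Eilenberg--Steenrod axioms for pairs of definable sets, continuous definable maps, and definable homotopies. The inclusion $\Ch_*(\Lambda)\to S_*(\abs\Lambda)$ induces an isomorphism in homology. For every definable $X$, the number $\beta(X)\coloneqq\sum_j\dim H_j(X)$ is finite.
\end{fact}

The next three lemmas are familiar over the reals. We include proofs which use neither flows nor Lebesgue numbers.

\begin{lemma}\label{lemma:retraction}
There is an augmentation-preserving chain map $\psi\from S_*(\abs\Lambda)\to\Ch_*(\Lambda)$ which, for every subcomplex $\Lambda'$, sends $S_*(\abs{\Lambda'})$ into $\Ch_*(\Lambda')$.
\end{lemma}
\begin{proof}
For a singular simplex $u$, let $\Lambda_u$ be the least subcomplex containing its image. By induction on the dimension we define $\psi u\in\Ch_*(\Lambda_u)$ and $hu\in S_*(\abs{\Lambda_u})$ with $u-\psi u=\partial hu+h\partial u$. The chain $u-h\partial u$ has boundary $\psi\partial u$, so it is a cycle in $S_*(\abs{\Lambda_u})/\Ch_*(\Lambda_u)$. This quotient has zero homology, hence $u-h\partial u=c+\partial c'$ with $c\in\Ch_*(\Lambda_u)$ and $c'\in S_*(\abs{\Lambda_u})$. Set $\psi u\coloneqq c$ and $hu\coloneqq c'$. Then $\partial\psi u=\psi\partial u$, and in degree zero $u-\psi u$ is a boundary.
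\end{proof}

\begin{lemma}\label{lemma:star}
Let $\xi$ be a complete $n$-type over $M$, and let $X,V\in\xi$, with $V$ open. There is an open $V'\in\xi$ such that $V'\subseteq V$ and $V'\cap X$ is definably contractible.
\end{lemma}
\begin{proof}
Triangulate $X\cap V$, identifying it with a union of open simplices of a finite complex. One of them, say $s$, belongs to $\xi$. The union of those having $s$ as a (possibly improper) face is open in $X\cap V$, hence of the form $V'\cap X$, and is star-shaped with respect to any point of $s$.
\end{proof}

\begin{lemma}[Morse inequality]\label{lemma:morse}
Let $\Omega\subseteq M^k$ be open and definable, and let $\mu\from\Omega\to M$ be a definable $\cC^2$ function such that all the sets $\Omega_{\le c}\coloneqq\set{x\in\Omega:\mu(x)\le c}$ are compact. If $\mu$ has at most $N$ critical points, all non-degenerate, then $\beta(\Omega)\le N$.
\end{lemma}
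\begin{proof}
By Hardt triviality, $\Omega_{\le c}$ is a definable deformation retract of $\Omega$ for large $c$. Triangulate it as in Fact~\ref{fact:omin}(\ref{point:tri}), and let $c_0<\ldots<c_q$ be the values of $\mu$ at the vertices. Then $\Omega_{<c_0}=\emptyset$, and both $\Omega_{\le c_i}$ and $\Omega_{<c_{i+1}}$ deformation retract linearly onto the subcomplex spanned by the vertices with $\mu\le c_i$. So it suffices to show that, for every $c$, the dimension of $H_*(\Omega_{\le c},\Omega_{<c})$ is the cardinality of the set $E$ of critical points with value $c$.

The first two derivatives of $\mu$ are bounded on a compact neighbourhood of $\Omega_{\le c}$ in $\Omega$. By Taylor's formula there is $\epsilon>0$ such that, for $x\in\Omega_{\le c}$ and $0\le t\le\epsilon$, the point $x-t\nabla\mu(x)$ is in $\Omega$ and
\[
\mu(x-t\nabla\mu(x))\le\mu(x)-\tfrac t2\abs{\nabla\mu(x)}^2 .
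\]
This homotopy shows that $(\Omega_{<c}\cup E,\Omega_{<c})\to(\Omega_{\le c},\Omega_{<c})$ is a homotopy equivalence of pairs. By excision, we may compute the homology of the first pair in a small closed ball around each point of $E$. Choose affine coordinates $(x^-,x^+)$ centred at this point in which its Hessian is diagonal, negative in $x^-$ and positive in $x^+$. On a small ball $\mu$ is convex in $x^+$, we have $\mu(0,x^+)\ge c$, and $\mu(x^-,0)<c$ for $x^-\ne0$. Therefore $(x^-,tx^+)$, for $0\le t\le1$, deforms our pair into a pair consisting of a ball and the same ball without its centre. The homology of the latter has dimension one.
\end{proof}

\section{Finiteness near a type}\label{sec:finiteness}

In this section we prove Theorem~\ref{athm:betti}. No automorphisms are involved. The set $K$ will be a cell, whose walls are chosen starting from the last coordinate. We have no control on the complexity of these walls, so it is important that the systems of equations which we count are written down \emph{before} the walls are chosen. For this reason we treat them as formal objects.

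\subsection{Systems and bands}

Fix $k\ge1$ and $m\ge0$, and variables $x=(x_1,\ldots,x_k)$ and $y_1,y_2,\ldots$ Let $f$ be a symbol for a function of $(x,y_1,\ldots,y_m)$ and, for $1\le i\le k$, let $g_i^-$ and $g_i^+$ be symbols for functions of $(x_1,\ldots,x_{i-1})$.

\begin{defin}Let $0\le l\le k$.
\begin{enumerate}
\item Let $\cR_l$ be the polynomial ring over $\mathbb Z$ in the variables above and in the formal partial derivatives, of all orders $\ge0$, of $f$ and of those $g_i^\pm$ with $i>l$. It is closed under differentiation with respect to each variable.
\item The \emph{$l$-walls} are the elements $x_i-g_i^-$ and $g_i^+-x_i$ of $\cR_l$, for $i>l$.
\item An \emph{$l$-system} consists of a tuple $u$ of \emph{unknowns}, made of $x_{l+1},\ldots,x_k$ and finitely many of the $y_i$, together with a tuple $G$ of elements of $\cR_l$ of the same length as $u$. Its \emph{Jacobian} is $\Delta\coloneqq\det(\partial G/\partial u)\in\cR_l$. Its \emph{parameters} are those $y_i$ not in $u$ which occur in $G$ or have $i\le m$.
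\end{enumerate}
\end{defin}

We now interpret the symbols. This depends on an order of differentiability $r\ge2$, which is always taken so large that the finitely many elements of $\cR_0$ under consideration only involve derivatives of order less than $r$. We interpret $f$ as a definable $\cC^r$ function on the whole of $M^{k+m}$.

\begin{defin}
An \emph{$l$-band} is given by an open definable set $K_l\subseteq M^l$, its \emph{base}, and, for $i=l+1,\ldots,k$, by definable $\cC^r$ functions $g_i^-<g_i^+$ on $K_{i-1}$, where
\[
K_i\coloneqq\set{(z,t)\in K_{i-1}\times M: g_i^-(z)<t<g_i^+(z)}.
\]
We refer to the band by the open set $K\coloneqq K_k$.

Let $\Sigma=(u,G)$ be an $l$-system, let $w\in K_l$ be a value of $(x_1,\ldots,x_l)$, and fix values of the parameters. A \emph{regular solution} of $\Sigma$ in $K$ \emph{over $w$} is a value of $u$ for which $x\in K$, $G=0$ and $\Delta\ne0$. We call $\Sigma$ \emph{$N$-bounded} on $K$ iff it has at most $N$ regular solutions over each $w\in K_l$, for all values of the parameters.
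\end{defin}

Regular solutions are isolated, so they form a finite set. Being $N$-bounded is a first-order condition, hence does not depend on the model in which it is checked.

\begin{rem}\label{rem:walls}
Suppose that the $l$-walls are bounded away from $0$ on a set $X\subseteq K$. If $z\in\overline X$ and $(z_1,\ldots,z_l)\in K_l$, then $z\in K$. Indeed, $(z_1,\ldots,z_i)\in K_i$ by induction on $i$, since $g_i^\pm$ are continuous on $K_{i-1}$.
\end{rem}

\subsection{Eliminating parameters}

Let $l\ge1$. An \emph{extended $l$-system} is defined as an $l$-system, with equations in $\cR_l$, except that $x_l$ is also among the unknowns. Its regular solutions in an $l$-band are taken over values $w$ of $(x_1,\ldots,x_{l-1})$. Moreover, its parameters come divided into a list $e_1,\ldots,e_j$ of \emph{free} ones, and the remaining ones, which we call \emph{constants}.

\begin{defin}\label{defin:derived}
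Let $\Sigma=(u,G)$ be an extended $l$-system with Jacobian $\Delta$ and $j\ge1$ free parameters. Let $\delta_1,\ldots,\delta_q$ list $\Delta$ and the $l$-walls, and set
\[
\rho\coloneqq\abs u^2+e_j^2+\delta_1^{-2}+\ldots+\delta_q^{-2}.
\]
\begin{enumerate}
\item The $l$-system $\Sigma^\flat$ has equations $G$. Its unknowns are obtained from $u$ by replacing $x_l$ with $e_j$.
\item The extended $l$-system $\Sigma^\sharp$ has unknowns $(u,e_j)$, free parameters $e_1,\ldots,e_{j-1}$, and one new constant $R$ besides those of $\Sigma$. Its equations are $G$ and $(\delta_1\cdots\delta_q)^2(\rho-R)$, read as an element of $\cR_l$ by clearing denominators.
\end{enumerate}
We define a finite set $\Sigma^*$ of $l$-systems by recursion on the number $j$ of free parameters: $\Sigma^*\coloneqq\emptyset$ if $j=0$, and $\Sigma^*\coloneqq\set{\Sigma^\flat}\cup(\Sigma^\sharp)^*$ otherwise.
\end{defin}

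\begin{lemma}\label{lemma:elimination}
Let $\Sigma$ be an extended $l$-system with $j$ free parameters. Let $f$ and an $l$-band $K$ be definable in $M\models T$, and suppose that every member of $\Sigma^*$ is $N$-bounded on $K$. Let $w\in M^{l-1}$, let $p$ be a gap of $M$, and let $J$ be an interval around $p$ with $\set w\times J\subseteq K_l$. Fix values in $M$ for the constants.

Then there is an interval $I\subseteq J$ around $p$ such that, for all values of the free parameters, $\Sigma$ has at most $2jN$ regular solutions in $K$ over $w$ with $x_l\in I$.
\end{lemma}
\begin{proof}
We argue by induction on $j$, for all $M$ at once. If $j=0$, there are finitely many regular solutions altogether. As $p$ is a gap, some interval around it avoids their $x_l$-coordinates.

Let $j\ge1$. Consider $M\seq R$, where $R>M$. Every element of $M\seq R$ is the germ at $+\infty$ of an $M$-definable function, so it is either infinite with respect to $M$ or infinitely close to a point of $M$. Hence $p$ extends to a unique gap of $M\seq R$, and every interval around the latter contains an interval around $p$ with endpoints in $M$. Apply the inductive hypothesis to $\Sigma^\sharp$ in $M\seq R$. We obtain an interval $I^\sharp\subseteq J$ around $p$, with endpoints in $M$, such that
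\begin{equation}\label{eq:sharp}
\parbox{0.8\textwidth}{for all values of $e_1,\ldots,e_{j-1}$, the system $\Sigma^\sharp$ has at most $2(j-1)N$ regular solutions in $K$ over $w$ with $x_l\in I^\sharp$.}
\end{equation}
This is a first-order property of $R$ over $M$. Therefore \eqref{eq:sharp} holds in $M$ for all sufficiently large $R\in M$. From now on we work in $M$.

Choose $a_1<a_2<a_3<a_4$ in $I^\sharp$, the first two on the left of $p$ and the last two on its right. We show that $I\coloneqq(a_2,a_3)$ works. Fix values of $e_1,\ldots,e_{j-1}$, write $s$ for the variable $e_j$, and let
\[
\Gamma\coloneqq\set{(u,s):(w,x_l,\ldots,x_k)\in K,\ G=0,\ \Delta\ne0}.
\]
By the Implicit Function Theorem, $\Gamma$ is a definable $\cC^1$ curve on which $s$ is a local coordinate. Fix $s_0\in M$. We have to count the points of $\Gamma$ with $s=s_0$ and $x_l\in I$.

Each such point is the beginning of a unique maximal continuous definable section $\gamma\from[s_0,s_1)\to\Gamma$ of the coordinate $s$, where $s_1\in M\cup\set{+\infty}$ depends on the point. Indeed, two sections over an interval agree on a definable clopen set, so they are either equal or disjoint. A maximal one exists because, by cell decomposition, the $s$-line splits into finitely many points and intervals over each of which $\Gamma$ is a finite disjoint union of continuous sections. The resulting \emph{arcs} $\gamma$ are pairwise disjoint.

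\begin{claim}
There are at most $2N$ arcs along which $x_l$ leaves $(a_1,a_4)$.
\end{claim}
\begin{claimproof}
The function $x_l$ has finitely many critical values on $\Gamma$. Choose regular values $t^-\in(a_1,a_2)$ and $t^+\in(a_3,a_4)$. Each arc in question contains a point where $x_l$ is $t^-$ or $t^+$. There, $dx_l$ does not vanish on the tangent line of $\Gamma$, which is the kernel of the differential of $G$ with respect to $(u,s)$. Hence this point is a regular solution of $\Sigma^\flat$ over $(w,t^-)$ or $(w,t^+)$, and $\Sigma^\flat$ is $N$-bounded.
\end{claimproof}

\begin{claim}
There are at most $2(j-1)N$ arcs along which $x_l$ stays in $(a_1,a_4)$.
\end{claim}
\begin{claimproof}
Along such an arc, $\rho$ tends to $+\infty$ as $s\to s_1$. Otherwise, by o-minimality, $\rho$ is bounded near $s_1$. Then $s_1$ is finite, $\gamma$ has a limit at $s_1$, and $\Delta$ and the $l$-walls stay bounded away from $0$. The limit has $x_l\in[a_1,a_4]\subseteq J$, so it lies in $\Gamma$ by Remark~\ref{rem:walls} and continuity. But then $\gamma$ extends beyond $s_1$, against maximality.

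There are finitely many arcs. So, for all large enough $R$, each of those under consideration contains a point where $\rho=R$ and $d\rho$ does not vanish on the tangent line of $\Gamma$. At this point the differential of the last equation of $\Sigma^\sharp$ is a non-zero multiple of $d\rho$. The point is therefore a regular solution of $\Sigma^\sharp$ with $x_l\in I^\sharp$, and we apply \eqref{eq:sharp}.
\end{claimproof}

Adding the two bounds gives $2jN$.
\end{proof}

\begin{pr}\label{pr:bands}
Let $0\le l\le k$, and let $\cS$ be a finite set of $l$-systems. The following holds for all sufficiently large $r$.

Let $A$ be cofinal in $B$, let $b\in B^k$ be generic over $A$, and let $f$ be $A$-definable and $\cC^r$. There is $N\in\omega$ such that every $A$-definable $Y\ni b$ includes an $A$-definable $l$-band $K\ni b$ on which all members of $\cS$ are $N$-bounded.
\end{pr}
\begin{proof}
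By downward induction on $l$. A $k$-system involves no $g_i^\pm$, so its sets of regular solutions form a definable family of finite sets which depends only on $f$. Uniform finiteness gives $N$, and we take as $K$ the interior of $Y$.

Assume the result for $l\ge1$, and let $\cS$ be a finite set of $(l-1)$-systems. In each $\Sigma\in\cS$, replace $g_l^\pm$ and their derivatives by new variables. This gives an extended $l$-system $\hat\Sigma$, all of whose parameters we declare free. As $g_l^\pm$ do not depend on any unknown, the regular solutions of $\Sigma$ over a point $w$ are regular solutions of $\hat\Sigma$ over $w$, for suitable values of the new parameters. Let $j$ bound the number of parameters of the systems $\hat\Sigma$, and let $N$ be given by the inductive hypothesis for $\bigcup_{\Sigma\in\cS}\hat\Sigma^*$. Neither depends on $Y$. We show that $2jN$ works for $\cS$.

Given $Y$, let $K\subseteq Y$ be the $l$-band provided by the inductive hypothesis. Let $w\coloneqq(b_1,\ldots,b_{l-1})$ and $M\coloneqq A\seq w$. Since $M$ is cofinal in $B$ and $b_l\notin M$, by Lemma~\ref{lemma:cofinal} the element $b_l$ realises a gap $p$ of $M$. The $M$-definable set $\set{t:(w,t)\in K_l}$ contains $b_l$, hence includes an interval around $p$. Apply Lemma~\ref{lemma:elimination} to each $\hat\Sigma$, and intersect the resulting intervals. The intersection has the form $(g_l^-(w),g_l^+(w))$, for some $A$-definable functions $g_l^\pm$.

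Consider the set of those $z$ such that
\begin{itemize}
\item the functions $g_l^\pm$ are $\cC^r$ near $z$, the interval $I_z\coloneqq(g_l^-(z),g_l^+(z))$ is non-empty, and $\set z\times I_z\subseteq K_l$;
\item for all values of the parameters, each $\hat\Sigma$ has at most $2jN$ regular solutions in $K$ over $z$ with $x_l\in I_z$.
\end{itemize}
This set is $A$-definable and contains $w$, which is generic over $A$, so its interior contains $w$. This interior, the functions $g_l^\pm$, and the restrictions of the $g_i^\pm$ for $i>l$, form the required $(l-1)$-band.
\end{proof}

\subsection{Betti numbers}

\begin{thm}\label{thm:betti}
Let $A\subseteq B,C$ be models of $T$, with $A$ cofinal in $B$. Let $b\in B^n$, and let $U\subseteq C^n$ be open and $C$-definable. There is $N\in\omega$ such that, for every $A$-definable $Y\ni b$, there is an $A$-definable $K$ with $b\in K\subseteq Y$ and $\beta(U\cap K(C))\le N$.
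\end{thm}
\begin{proof}
If $b\in A^n$, take $K=\set b$. Otherwise, let $b'$ be a maximal subtuple of $b$ which is generic over $A$. Then $b=h(b')$, where $h$ is a continuous $A$-definable section of a coordinate projection, defined on an open set. As $h$ is a homeomorphism onto its image, we may replace $b$, $U$, $Y$ by $b'$, $h\inverse(U)$, $h\inverse(Y)$. So we assume that $b\in B^k$ is generic over $A$.

Write $U=X_e$, with $X$ definable over $A$ and $e\in C^m$ generic over $A$. By Fact~\ref{fact:omin}(\ref{point:fibre}) we may take $X$ open. Let $v$ be a $k$-tuple of new variables, let $\delta_1,\ldots,\delta_q$ list the symbol $f$ and the $0$-walls, and set
\[
\mu\coloneqq\abs x^2+\delta_1^{-2}+\ldots+\delta_q^{-2}-v\cdot x .
\]
Let $\Sigma$ be the $0$-system with unknowns $x$ and equations $(\delta_1\cdots\delta_q)^3\,\partial\mu/\partial x_i$, for $1\le i\le k$. It depends only on $k$ and $m$. Take $r$ large enough for Proposition~\ref{pr:bands} to apply to $\set\Sigma$. By Fact~\ref{fact:omin}(\ref{point:zero}), applied in $A$, we may interpret $f$ as an $A$-definable $\cC^r$ function which is non-zero precisely on $X$. Let $N$ be given by the proposition and, given $Y$, let $K\subseteq Y$ be an $A$-definable $0$-band containing $b$ on which $\Sigma$ is $N$-bounded.

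Work in $C$, give $(y_1,\ldots,y_m)$ the value $e$, and let $\Omega\coloneqq U\cap K(C)$. For every $v$, the sublevel sets of $\mu\from\Omega\to C$ are bounded, and on them the $\delta_i$ are bounded away from $0$. By Remark~\ref{rem:walls} they are compact. By Sard's Theorem, we may choose as $v$ a regular value of the gradient of $\abs x^2+\sum_i\delta_i^{-2}$ on $\Omega$. Then the critical points of $\mu$ are non-degenerate, so they are regular solutions of $\Sigma$, and there are at most $N$ of them. We conclude by Lemma~\ref{lemma:morse}.
\end{proof}

\section{Twisted fixed points}\label{sec:fixed}

In this section we fix $(C,\sigma)\models T_\sigma$, and all definable sets live in $C$. We denote by $\pi_1,\pi_2$ the two projections $C^n\times C^n\to C^n$.

\subsection{Solvability}

\begin{defin}Let $Z\subseteq C^n\times C^n$ be definable.
\begin{enumerate}
\item We call $Z$ \emph{solvable} iff there are a model $D\supseteq C$ of $T_\sigma$ and $a\in D^n$ with $(a,\sigma(a))\in Z(D)$.
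\item A \emph{cover} is a finite family of non-empty open definable sets with union $C^n$.
\item If $\cV$ is a cover, we set $Z_\cV\coloneqq Z\cap\bigcup_{V\in\cV}(\overline V\times\sigma\overline V)$.
\end{enumerate}
\end{defin}

\begin{lemma}\label{lemma:solvable}
If $Z$ is compact and $Z_\cV\ne\emptyset$ for every cover $\cV$, then $Z$ is solvable.
\end{lemma}
\begin{proof}
Any two covers have a common refinement, so the closed sets $Z_\cV$ have the finite intersection property. Extend them to a family $\cF$ of closed definable subsets of $Z$ which is maximal with this property, and let $(a,a')$ lie in all members of $\cF$, in an elementary extension of the $L$-structure $C$. By maximality, every closed definable set either includes a member of $\cF$ or is disjoint from one.

Let $F\subseteq C^n$ be closed and definable. We claim that $a\in F$ if and only if $a'\in\sigma F$. If not, some $E\in\cF$ is included in one of $F\times C^n$ and $C^n\times\sigma F$, and disjoint from the other. Then $F_1\coloneqq\pi_1E$ and $F_2\coloneqq\sigma\inverse\pi_2E$ are disjoint compact sets. Using the distances from $F_1$ and $F_2$, we find a cover $\cV=\set{V_1,V_2}$ with $\overline{V_1}\cap F_1=\overline{V_2}\cap F_2=\emptyset$. It follows that $Z_\cV\cap E=\emptyset$, a contradiction.

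Every definable set is a Boolean combination of closed definable sets. Hence $\sigma\cup\set{a\mapsto a'}$ is an elementary map, and it extends to an automorphism of a larger model.
\end{proof}

If $V$ belongs to a cover $\cV$, let $\st(V,\cV)$ be the union of the members of $\cV$ meeting $V$.

\begin{lemma}\label{lemma:refine}
For every cover $\cV$ there is a cover $\cV'$ such that each $\st(V',\cV')$, for $V'\in\cV'$, is included in a member of $\cV$.
\end{lemma}
\begin{proof}
Let $\cV=\set{V_1,\ldots,V_q}$. Distance functions give continuous definable $\lambda_i\from C^n\to[0,1]$ with sum $1$ such that $\lambda_i$ is positive precisely on $V_i$. Cover $[0,1]^q$ by finitely many open cubes of side $1/(3q)$, and let $\cV'$ consist of their non-empty preimages under $(\lambda_1,\ldots,\lambda_q)$. If $x\in V'\in\cV'$, then $\lambda_i(x)\ge1/q$ for some $i$, and $\lambda_i$ is positive on $\st(V',\cV')$.
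\end{proof}

\subsection{A trace argument}

For $Z\subseteq C^n\times C^n$ and $V\subseteq C^n$, write $Z[V]\coloneqq Z\cap\pi_1\inverse(V)$.

\begin{defin}
Let $\cZ$ be a non-empty family of definable subsets of $C^n\times C^n$, directed downwards by inclusion. For open definable $V',V\subseteq C^n$, we write $V'\trianglelefteq V$ iff $V'\subseteq V$ and every $Z\in\cZ$ includes some $Z'\in\cZ$ such that the map $\rH_*(Z'[V'])\to\rH_*(Z[V])$ induced by inclusion is zero.
\end{defin}

Note that this map stays zero if we shrink $V'$ or $Z'$.

\begin{thm}\label{thm:fixed}
Let $\cZ$ be as above, and assume the following.
\begin{enumerate}[label=(\roman*)]
\item\label{point:acyclic} Every $Z\in\cZ$ is bounded and acyclic.
\item\label{point:invariant} For every $Z\in\cZ$ there is $Z'\in\cZ$ with $\pi_2Z'\subseteq\sigma(\pi_1Z)$.
\item\label{point:lc} For every complete $n$-type $\xi$ over $C$ and every open $V\in\xi$, there is an open $V'\in\xi$ with $V'\trianglelefteq V$.
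\end{enumerate}
Then the closure of every member of $\cZ$ is solvable.
\end{thm}
\begin{proof}
Fix $Z_*\in\cZ$ and a cover $\cV$. By Lemma~\ref{lemma:solvable}, it suffices to find $V\in\cV$ such that $Z_*$ meets $V\times\sigma V$.

By~\ref{point:lc} and compactness of the space of types, for every cover there is another one, each member of which is $\trianglelefteq$ some member of the first. Combining this with Lemma~\ref{lemma:refine}, we find covers $\cV=\cV_n,\cV_{n-1},\ldots,\cV_0,\cV_{-1}$ such that, for $0\le j\le n$,
\begin{equation}\label{eq:covers}
\text{for every $V'\in\cV_{j-1}$ there is $V\in\cV_j$ with $\st(V',\cV_{j-1})\trianglelefteq V$.}
\end{equation}
Triangulate the compact set $\overline{\pi_1Z_*}$ compatibly with the members of $\cV_{-1}$. Let $\Lambda$ be the subcomplex formed by the closed simplices that meet $\pi_1Z$ for every $Z\in\cZ$, together with their faces. It has dimension at most $n$, and we regard $\abs\Lambda$ as a subset of $C^n$. As $\cZ$ is directed, $\pi_1Z\subseteq\abs\Lambda$ for some $Z\in\cZ$. By~\ref{point:invariant}, there is $Z_n\in\cZ$ such that
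\[
Z_n\subseteq Z_*\qquad\text{and}\qquad\pi_2Z_n\subseteq\sigma\abs\Lambda.
\]

\begin{claim}
There is an augmentation-preserving chain map $\phi\from\Ch_*(\Lambda)\to S_*(Z_n)$ such that, for every simplex $s$ of $\Lambda$, some member of $\cV$ includes both the open star of $s$ and the image under $\pi_1$ of the support of $\phi(s)$.
\end{claim}
\begin{claimproof}
We first assign to each $j$-simplex $s$ a set $V_s\in\cV_j$. A member of $\cV_{-1}$ containing a vertex includes its open star, because it is open and compatible with the triangulation. The closed star of a vertex $v$ is covered by the open stars of $v$ and of its neighbours, and these all meet the open star of $v$. So, by~\eqref{eq:covers}, the closed star of $v$ is included in some $V_v\in\cV_0$.

Let $s$ have dimension $j\ge1$, and let $W_s$ be the union of the $V_{s'}$, for $s'$ a facet of $s$. Inductively, $V_{s'}$ includes $V_v$ for each vertex $v$ of $s'$, hence includes $s$. So the $V_{s'}$ meet each other, and~\eqref{eq:covers} gives $V_s\in\cV_j$ with $W_s\trianglelefteq V_s$. Each $V_s$ includes the open star of $s$, and is included in a member of $\cV$.

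Since $\Lambda$ is finite and $\cZ$ is directed, we can now choose $Z_n\supseteq Z_{n-1}\supseteq\ldots\supseteq Z_0$ in $\cZ$ such that, for all $j\ge1$ and all $j$-simplices $s$, the map
\[
\rH_*(Z_{j-1}[W_s])\to\rH_*(Z_j[V_s])
\]
is zero. We define $\phi(s)\in S_j(Z_j[V_s])$ by induction on $j=\dim s$. A vertex $v$ of $\Lambda$ belongs to a closed simplex meeting $\pi_1Z_0$, so $Z_0[V_v]\ne\emptyset$; let $\phi(v)$ be any of its points. For $j\ge1$, the chain $\phi(\partial s)$ is a reduced cycle in $Z_{j-1}[W_s]$. It is therefore the boundary of a chain in $Z_j[V_s]$, which we take as $\phi(s)$.
\end{claimproof}

If $u$ is a definable singular simplex in $Z_n$, then
\[
\tau(u)\coloneqq\sigma\inverse\circ\pi_2\circ u\circ\sigma
\]
is a definable singular simplex in $\abs\Lambda$: it is obtained by applying $\sigma\inverse$ to the parameters defining $\pi_2\circ u$. Standard simplices and their face maps are $\emptyset$-definable, so $\tau$ extends to an augmentation-preserving chain map $S_*(Z_n)\to S_*(\abs\Lambda)$. Let $\psi$ be given by Lemma~\ref{lemma:retraction}, and consider
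\[
\theta\from\Ch_*(\Lambda)\xrightarrow{\ \phi\ }S_*(Z_n)\xrightarrow{\ \tau\ }S_*(\abs\Lambda)\xrightarrow{\ \psi\ }\Ch_*(\Lambda).
\]
Because $Z_n$ is acyclic, $\theta$ is zero on $H_j$ for $j>0$. On $H_0$ it has rank one and preserves the augmentation, so it has trace $1$. By the Hopf trace formula, the alternating sum of the traces of $\theta$ on the spaces $\Ch_j(\Lambda)$ equals $1$. In particular, some simplex $s$ occurs in $\theta(s)$ with non-zero coefficient.

The complement in $\abs\Lambda$ of the open star of $s$ is a subcomplex not containing $s$. By the choice of $\psi$, the support of $\tau\phi(s)$ cannot be included in it. Thus there is a point $(x,y)$ in the support of $\phi(s)$ such that $\sigma\inverse(y)$ lies in the open star of $s$. By the claim, some $V\in\cV$ contains both $x$ and $\sigma\inverse(y)$, that is, $(x,y)\in Z_*\cap(V\times\sigma V)$.
\end{proof}

\section{The Intermediate Value Property}\label{sec:ivp}

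When $\cZ$ consists of the graph of a single map, the hypotheses of Theorem~\ref{thm:fixed} can be checked without Section~\ref{sec:finiteness}.

\begin{thm}\label{thm:brouwer}
Let $M\models T_\sigma$ be existentially closed, let $X\subseteq M^n$ be compact and acyclic, and let $\Phi\from X\to\sigma X$ be definable and continuous. There is $x\in X$ with $\sigma(x)=\Phi(x)$.
\end{thm}
\begin{proof}
Let $Z$ be the graph of $\Phi$, which is compact, and let $\cZ\coloneqq\set Z$. Conditions~\ref{point:acyclic} and~\ref{point:invariant} of Theorem~\ref{thm:fixed} are clear. For~\ref{point:lc}, note that $Z[V']$ is homeomorphic to $V'\cap X$. If $X\in\xi$, take the $V'$ given by Lemma~\ref{lemma:star}, and otherwise take $V'\coloneqq V\setminus X$. So $Z$ is solvable, and $M$ contains a solution.
\end{proof}

\begin{thm}\label{thm:ivp}
Let $M\models T_\sigma$ be existentially closed, and let $F\from M^{n+1}\to M$ be definable and continuous. Then $h(t)\coloneqq F(t,\sigma(t),\ldots,\sigma^n(t))$ maps convex sets to convex sets.
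\end{thm}
\begin{proof}
Up to replacing $F$ by $\pm(F-d)$ for some $d\in M$, it suffices to show that if $a<b$ and $h(a)<0<h(b)$ then $h$ has a zero in $[a,b]$. Set
\begin{gather*}
Q\coloneqq\prod_{i=0}^n[\sigma^i(a),\sigma^i(b)],\\
Z\coloneqq\set{(x,y)\in Q\times\sigma Q: y_i=x_{i+1}\text{ for all }i<n}.
\end{gather*}
We have $(x,\sigma(x))\in Z$ if and only if $x=(c,\sigma(c),\ldots,\sigma^n(c))$ for some $c\in[a,b]$. So it is enough to prove that the compact set $\set{(x,y)\in Z:F(x)=0}$ is solvable.

For positive $\epsilon\in M$, let $\kappa\from M\to[\sigma^{n+1}(a),\sigma^{n+1}(b)]$ be a continuous definable function with value $\sigma^{n+1}(b)$ on $(-\infty,-\epsilon]$ and value $\sigma^{n+1}(a)$ on $[\epsilon,+\infty)$. Apply Theorem~\ref{thm:brouwer} to the map $Q\to\sigma Q$ given by
\[
(x_0,\ldots,x_n)\mapsto(x_1,\ldots,x_n,\kappa(F(x_0,\ldots,x_n))).
\]
We obtain $c\in[a,b]$ with $\sigma^{n+1}(c)=\kappa(h(c))$. If $h(c)\le-\epsilon$ then $c=b$, and if $h(c)\ge\epsilon$ then $c=a$. Both contradict $h(a)<0<h(b)$, so $\abs{h(c)}<\epsilon$.

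Let $\cV$ be a cover of $M^{n+1}$. Every point of $Z$ of the form $(x,\sigma(x))$ belongs to $Z_\cV$. By the above, the continuous function $\abs{F\circ\pi_1}$ has infimum $0$ on the compact set $Z_\cV$, hence vanishes somewhere on it. We conclude by Lemma~\ref{lemma:solvable}.
\end{proof}

\begin{co}
If a difference polynomial over an ordered difference field changes sign between $a$ and $b$, then it has a zero between $a$ and $b$ in some ordered difference field extension.
\end{co}
\begin{proof}
By Remark~\ref{rem:rc}, the field embeds in an existentially closed model of $\RCF_\sigma$.
\end{proof}

\section{The Amalgamation Property}\label{sec:ap}
\subsection{Amalgamating o-minimal fields}

\begin{pr}\label{pr:transfer}
Let $A\subseteq B,C$ be models of $T_\sigma$, with $A$ cofinal in $B$, and let $b\in B^n$. If $Y$ is $A$-definable and $(b,\sigma(b))\in Y(B)$, then $Y(C)$ is solvable.
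\end{pr}
\begin{proof}
Let $\cZ$ be the family of bounded $A$-definable cells containing $(b,\sigma(b))$, evaluated in $C$. By Lemma~\ref{lemma:cofinal} and cell decomposition,
\begin{equation}\label{eq:closure}
\parbox{0.8\textwidth}{every $A$-definable set containing $(b,\sigma(b))$ includes the closure of a member of $\cZ$.}
\end{equation}
So $\cZ$ is directed, and it is enough to verify the hypotheses of Theorem~\ref{thm:fixed}.

Cells are definably contractible, which gives~\ref{point:acyclic}. If $Z\in\cZ$, then $\pi_1Z$ is $A$-definable and contains $b$. Applying $\sigma$ to its parameters, we get an $A$-definable set which contains $\sigma(b)$, and whose set of $C$-points is $\sigma(\pi_1Z)$. Here we use that the automorphisms of $B$ and $C$ agree on $A$. Now~\ref{point:invariant} follows from~\eqref{eq:closure}.

To check~\ref{point:lc}, fix a complete type $\xi$ over $C$ and an open $V\in\xi$.

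\textbf{Case 1.} There is $Z\in\cZ$ with $\pi_1Z\notin\xi$.

Choose $Z'\in\cZ$ with $\overline{Z'}\subseteq Z$. The set $\pi_1\overline{Z'}$ is compact and not in $\xi$, so $V'\coloneqq V\setminus\pi_1\overline{Z'}$ is an open member of $\xi$. As $Z'[V']=\emptyset$, we have $V'\trianglelefteq V$.

\textbf{Case 2.} For all $Z\in\cZ$ we have $\pi_1Z\in\xi$.

Write $\rH^*$ for the dual of $\rH_*$ and, for $W$ open and definable, consider the direct limit along restriction maps
\[
\mathcal H(W)\coloneqq\varinjlim_{Z\in\cZ}\rH^*(Z[W]).
\]
By~\eqref{eq:closure}, the limit does not change if $Z$ ranges over all $A$-definable sets containing $(b,\sigma(b))$. Apply Theorem~\ref{thm:betti} to this tuple and to $U\coloneqq V\times C^n$. It shows that cofinally many terms of the limit defining $\mathcal H(V)$ have dimension at most some fixed $N$, so $\mathcal H(V)$ is finite-dimensional. Hence there is $Z_0\in\cZ$ such that $\rH^*(Z_0[V])\to\mathcal H(V)$ is surjective.

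By Lemma~\ref{lemma:star}, there is an open $V'\in\xi$, included in $V$, such that $V'\cap\pi_1Z_0$ is definably contractible. Being a cell, $Z_0$ is definably homeomorphic over $\pi_1Z_0$ to $\pi_1Z_0\times(0,1)^d$ for some $d$. Therefore $Z_0[V']$ is acyclic. The composition
\[
\rH^*(Z_0[V])\to\mathcal H(V)\to\mathcal H(V')
\]
factors through $\rH^*(Z_0[V'])=0$. Its first map is onto, so its second map is zero.

Now let $Z\in\cZ$ be arbitrary. The map $\rH^*(Z[V])\to\mathcal H(V')$ factors through $\mathcal H(V)$, hence is zero. Its domain is finite-dimensional, so $\rH^*(Z[V])\to\rH^*(Z'[V'])$ is already zero for some $Z'\subseteq Z$ in $\cZ$. Dualising, we obtain $V'\trianglelefteq V$.
\end{proof}

\begin{thm}\label{thm:ap}
The category of models of $T_\sigma$ has the Amalgamation Property.
\end{thm}
\begin{proof}
Let $A\subseteq B,C$ be models of $T_\sigma$. We first arrange for $A$ to be cofinal in $B$. For $M\models T_\sigma$, let $M^\infty\coloneqq M\seq{a_i:i\in\omega}$, where each $a_i$ is larger than all of $M\seq{a_0,\ldots,a_{i-1}}$. The type at $+\infty$ is invariant under automorphisms, and restricts to the type at $+\infty$ over each submodel. So $\sigma$ extends to $M^\infty$ by fixing every $a_i$, and the inclusions extend to embeddings of $A^\infty$ in $B^\infty$ and $C^\infty$. The $a_i$ are cofinal in $B^\infty$, and a solution of the new amalgamation problem solves the old one.

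So assume that $A$ is cofinal in $B$. We need the union of $T_\sigma$ and the diagrams of $B$ and $C$, with shared constants for $A$, to be consistent. Modulo $T_\sigma$ and the diagram of $A$, a finite part of the diagram of $B$ follows from a single true statement $(b,\sigma(b))\in Y$, where $b$ is a finite tuple of distinct elements of $B\setminus A$ and $Y$ is $A$-definable. By Proposition~\ref{pr:transfer}, this statement can be satisfied in an extension of $C$. The conclusion follows by compactness.
\end{proof}

\begin{co}\label{co:fields}
The categories of ordered difference fields and of ordered domains with an automorphism have the Amalgamation Property.
\end{co}
\begin{proof}
By Remark~\ref{rem:rc} and Theorem~\ref{thm:ap} for $T=\RCF$.
\end{proof}

\subsection{Groups and valuations}

\begin{rem}\label{rem:oags}
Corollary~\ref{co:fields} implies~\cite[Theorem~A]{DM}, which we have not used. If $G$ is an oag, order the group ring $\mathbb Z[G]$ by the sign of the coefficient of the largest element of the support. This is a functor from oags to ordered domains, and $G$ embeds in the ordered group of positive units of $\mathbb Z[G]$. Apply it to an amalgamation problem of oags with an automorphism, and let $D$ be an ordered difference field solving the resulting problem. Then $(D^{>0},\cdot,<,\sigma)$ solves the original one.
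\end{rem}

\begin{rem}\label{rem:two}
The same argument applies to any number of automorphisms. Oags with two automorphisms, not required to commute, do not have the AP by~\cite[Example~5.12]{DM}. Hence neither do ordered fields with two automorphisms.
\end{rem}

Following~\cite{vdDL}, a convex subring $\mathcal O$ of $M\models T$ is \emph{$T$-convex} iff it is closed under all continuous $\emptyset$-definable functions $M\to M$. For $T=\RCF$, every convex subring is $T$-convex. Let $T_\sigma^{\mathrm{cvx}}$ be the theory of models of $T_\sigma$ with a predicate for a $T$-convex subring $\mathcal O$, not necessarily proper, such that $\sigma\mathcal O=\mathcal O$.

\begin{co}\label{co:valued}
The category of models of $T_\sigma^{\mathrm{cvx}}$ has the Amalgamation Property.
\end{co}
\begin{proof}
Let $A\subseteq B,C$ be models. Adjoin to each of them an element $a$ realising the cut immediately above its valuation ring. These cuts are $\sigma$-invariant, so we may extend $\sigma$ by setting $\sigma(a)=a$. Those of $B$ and $C$ restrict to that of $A$, so $A\seq a$ embeds in $B\seq a$ and $C\seq a$. Let $D\models T_\sigma$ be an amalgam, and let $\mathcal O_D$ be the convex hull in $D$ of $\mathcal O_B\cup\mathcal O_C$.

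This set is $\sigma$-invariant. It is bounded by $a$, so it intersects $B$ in $\mathcal O_B$ and $C$ in $\mathcal O_C$. It is the convex hull of one of $\mathcal O_B$, $\mathcal O_C$, hence a subring. Finally, it is $T$-convex because, if $F$ is continuous and $\emptyset$-definable, then so is $x\mapsto\max_{\abs z\le\abs x}\abs{F(z)}$.
\end{proof}

\section{Dependence}\label{sec:nip}

Let $T'$ be one of $T_\sigma$, $T_\sigma^{\mathrm{cvx}}$, and the theory of ordered domains with an automorphism and its inverse. Each of these is universal and, by Section~\ref{sec:ap}, has the AP. After naming the negations of atomic formulas, we view $T'$ as a positive theory as in~\cite[Subsection~6.2]{DM}. Its positive formulas are then the existential ones, and its positively existentially closed models are the existentially closed ones. The substructure generated by the empty set is the same in all models, so any two models embed in a third.

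\begin{defin}[{\cite[Definition~6.20]{DM}}]
The theory $T'$ has the \emph{Independence Property} iff there are existential formulas $\phi(x;y)$ and $\psi(x;y)$, contradictory modulo $T'$, and tuples $(a_i)_{i\in\omega}$ and $(b_W)_{W\subseteq\omega}$ in a model of $T'$, such that $\phi(a_i;b_W)$ holds for $i\in W$ and $\psi(a_i;b_W)$ holds for $i\notin W$. If it does not, it is $\NIP$.
\end{defin}

The passage from amalgamation to dependence is the one in~\cite[Proposition~6.31]{DM}. We spell it out in our setting.

\begin{thm}\label{thm:nip}
Let $T'$ be as above.
\begin{enumerate}
\item Tuples from existentially closed models of $T'$ with the same quantifier-free type satisfy the same existential formulas.
\item The positive theory $T'$ is $\NIP$.
\end{enumerate}
\end{thm}
\begin{proof}
If tuples from two models have the same quantifier-free type in the language of $T'$, then they generate isomorphic substructures, and by the AP they may be identified in a common extension. Existential formulas pass to extensions, and come back to existentially closed models. This proves the first point.

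It also shows that, if $\phi$ and $\psi$ are contradictory existential formulas, then a realisation of $\phi$ and one of $\psi$ never have the same quantifier-free type. By compactness, there is a quantifier-free $\chi$ which follows from $\phi$ and contradicts $\psi$. If $T'$ had the Independence Property, we would thus have $\chi(a_i;b_W)$ if and only if $i\in W$, in some model $M$. In the case of ordered domains we may take $M$ real closed, and $T=\RCF$.

As $\sigma$ commutes with all function symbols, $\chi(x;y)$ is equivalent to
\[
\chi_0(\sigma^{-d}(x),\ldots,\sigma^d(x);\sigma^{-d}(y),\ldots,\sigma^d(y))
\]
for some $d\in\omega$ and some quantifier-free $\chi_0$ not mentioning $\sigma^{\pm1}$. If the predicate $\mathcal O$ occurs, replace each subformula $t\in\mathcal O$ by $\abs t<a$, where $a$ realises the cut immediately above $\mathcal O$ in an elementary extension of the $L$-structure $M$. This does not change truth values on $M$. We obtain an $L$-formula with the Independence Property in the classical sense, which is impossible because o-minimal theories are $\NIP$~\cite{Sim}.
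\end{proof}

Our arguments use the field structure both for differentiating and for triangulating, and a trace only accounts for one automorphism. We do not know the answers to the following.

\begin{question}
Do the models of an arbitrary o-minimal theory, equipped with an automorphism, have the Amalgamation Property?
\end{question}

\begin{question}
Do ordered fields with two commuting automorphisms have the Amalgamation Property?
\end{question}

\end{document}
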